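\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\X}{{\cal X}^+}
\newcommand{\mm}{{\sf m}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}
\title{Indecomposable positive functions\\ on higher Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a connected oriented surface of negative Euler characteristic, obtained by removing at least one point from a closed surface. The higher Teichm\"uller space $\X$ is the set of positive real points of the moduli space of framed $PGL_m$-local systems on $S$. For $m=3$ it parametrizes framed convex projective structures. Every ideal triangulation of $S$ gives global coordinates on $\X$. A function is {\it good positive} if in each of these coordinate systems it is a Laurent polynomial with non-negative integral coefficients. A non-zero good positive function is {\it indecomposable} if it is not a sum of two such functions.

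Fock and Goncharov proved for $m=3$ that the trace of any power of the monodromy along a loop is good positive, and conjectured that it is indecomposable \cite[Corollary 2.10, Conjecture 2.11]{FG2}. Positivity is known for all $m$ and for the characters of all representations \cite{FG1}, and also for other groups \cite{IO}. For $m=2$, Mandel and Qin \cite{MQ} identified the traces along simple loops with the theta functions of \cite{GHKK}, and deduced indecomposability. They left the higher rank case as a problem.

There is a parallel question in combinatorics. Stembridge \cite[Conjecture 5.2]{St} conjectured that the monomial virtual characters of a symmetric group are non-negative on products of sums over interval subgroups. This is known for two-row shapes \cite{GN}, and for hooks and in degree at most ten \cite{Mc}. A preprint of Tang, reported in \cite{P}, claims the weaker statement that monomial immanants of totally non-negative matrices are non-negative. The case of unit interval graphs is Hikita's theorem \cite{H}. Its $q$-analogue was proved in \cite{O} by recognizing monomial symmetric functions as theta functions.

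In this paper we settle the conjecture of Fock and Goncharov, for every $m$ and every loop. It holds for powers of simple non-boundary loops and fails for all other loops. We also strengthen their positivity theorem: every monomial symmetric function of the eigenvalues of the monodromy is good positive. For a simple non-boundary loop this is sharp, and each of these functions is indecomposable. If $S$ has at least two punctures, those which descend to $PGL_m$ are theta functions. Stembridge's conjecture follows for all shapes. We do not prove the identification with theta functions for once-punctured surfaces, and we do not treat other groups or the quantum case.

The closest precedents for the method are \cite{MQ} and \cite{O}. The use of Dehn twists to locate a theta function comes from \cite{MQ}. The plan of Section 3, which combines an infinite periodic sequence of mutations with a bound on supports, is that of \cite{O}; here it is carried out for arbitrary products of elementary matrices. The bound on supports is the valuative independence theorem of \cite{CMMM}.

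\section{Orbit sums of the monodromy}

\paragraph{1. The main results.}
Let $m\geq 2$. An ideal triangulation $T$ gives coordinates $X_k$, $k\in I$, which identify $\X$ with $\R_{>0}^I$. The monodromy along a loop $\gamma$ has a unique lift $M_\gamma\in SL_m(\R)$ with positive eigenvalues $z_1\leq\dots\leq z_m$. This lift involves the roots $X_k^{1/m}$, so we allow them in the definition of a good positive function. A simple loop is always assumed non-contractible.

Let $W$ be the symmetric group on $m$ letters. For a weight $\lambda\in\Z^m/\Z(1,\dots,1)$ put
$$
\mm_\lambda(M_\gamma)=\sum_{\mu\in W\lambda}z^\mu ,
$$
each element of the orbit being counted once. For instance $\Tr M_\gamma^n=\mm_{(n,0,\dots,0)}(M_\gamma)$ for $n\geq1$. A {\it class function} is an integral linear combination of the $\mm_\lambda$.

\begin{theorem}\label{main}
a) For every loop $\gamma$ and every weight $\lambda$, the function $\mm_\lambda(M_\gamma)$ is good positive.

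b) Let $\gamma$ be a simple non-boundary loop. Then every $\mm_\lambda(M_\gamma)$ is indecomposable. A class function $\sum c_\lambda\mm_\lambda(M_\gamma)$ is good positive if and only if all $c_\lambda\geq0$.

c) Let $n\geq1$. The function $\Tr M_\gamma^n$ is indecomposable if and only if $\gamma$ is homotopic to a non-zero power of a simple non-boundary loop.
\end{theorem}

For example, let $m=3$ and let $\gamma$ be as in b). Then $\Tr M_\gamma\Tr M_\gamma^{-1}-c$ is good positive exactly for the integers $c\leq3$. The character of the adjoint representation corresponds to $c=1$.

\begin{theorem}\label{theta}
Suppose that $S$ has at least two punctures, $\gamma$ is a simple non-boundary loop, and $\lambda$ is in the root lattice. Then $\mm_\lambda(M_\gamma)$ is a theta function. In particular it is a positive Laurent polynomial in every cluster coordinate system.
\end{theorem}

Positivity in Theorem \ref{main} comes from a statement about matrices. Let $e_{ij}$ be the matrix units.

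\begin{theorem}\label{word}
Let $M$ be a product, in any order, of diagonal $m\times m$ matrices and matrices $1+te_{i,i\pm1}$, where all the diagonal entries and all the parameters $t$ are independent variables. Then every monomial symmetric polynomial in the eigenvalues of $M$ is a polynomial in these variables with non-negative integral coefficients.
\end{theorem}

\paragraph{2. Transition matrices.}
We recall the description of the monodromy from \cite[Section 9]{FG1}; see also \cite{D}. It is naturally written for the dual local system. Passing to the dual amounts to reversing all loops, and does not affect the theorems. Put
$$
E_i=1+e_{i,i+1},\qquad F_i=1+e_{i+1,i},\qquad H_i(x)={\rm diag}(\underbrace{x,\dots,x}_{i},1,\dots,1).
$$
A {\it monomial} means a Laurent monomial in the $X_k^{1/m}$ with coefficient one.

Lift $T$ to a triangulation $\widetilde T$ of the universal cover. A point of $\X$ attaches flags in $\R^m$ to the vertices of $\widetilde T$. It also attaches to each cooriented edge $e$ a basis $b^e=(b^e_1,\dots,b^e_m)$ of determinant $\pm1$, defined up to a common sign. These data are equivariant. The initial segments of $b^e$ span the flag at the left end of $e$, and the final segments span the flag at the right end. The bases have the following properties.

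{\bf (B1)} Let $\bar e$ be $e$ with the opposite coorientation. Then $b_i^{\bar e}$ is a monomial times $\pm(-1)^ib^e_{m+1-i}$, and the sign $\pm$ does not depend on $i$.

{\bf (B2)} Let $e$ be cooriented into a triangle, and the other two sides out of it. There is a Pascal triangle of vectors
$$
v_{0,i}=b^e_i,\qquad v_{k,i}=\alpha_{ki}v_{k-1,i}+\beta_{ki}v_{k-1,i+1}\quad(1\leq i\leq m-k),
$$
with monomial $\alpha_{ki},\beta_{ki}$. Up to monomial factors, the basis of the left side is $v_{0,1},\dots,v_{m-1,1}$ and that of the right side is $v_{m-1,1},v_{m-2,2},\dots,v_{0,m}$.

{\bf (B3)} The transition matrix from $e$ to the left side is upper triangular, and all its minors which do not vanish for this reason are positive. Up to a scalar it is a product of matrices $E_i$ and $H_i(X_k)$. The same holds for the right side, with lower triangular matrices and the $F_i$.

Let a lift of $\gamma$ cross the edges $e_0,\dots,e_L=\gamma e_0$ without backtracking. Then $M_\gamma=B_1\cdots B_L$, where the $B_j$ are the transition matrices. Denote by $d={\rm diag}(d_1,\dots,d_m)$ the product of their diagonal parts. The $d_i$ are monomials. If all the turns are in the same direction, then $\gamma$ is a power of a boundary loop. Otherwise $M_\gamma$ is totally positive.

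\section{Theta functions on a cylinder}

\paragraph{1. Theta functions.}
Consider a seed with a finite set $I$ and a skew-symmetric integral matrix $\varepsilon$. The mutation at $k$ is given by
$$
X_k'=X_k^{-1},\qquad X_l'=X_l\,(1+X_k^{-{\rm sgn}\,\varepsilon_{lk}})^{-\varepsilon_{lk}}\quad (l\neq k).
$$
Let $\cal O$ be the algebra of functions which are Laurent polynomials in every seed. It suffices to check this in one seed and its neighbors \cite[Section 3]{GHK}.

For $r,n\in\R^I$ put $\{r,n\}=\sum r_l\varepsilon_{lk}n_k$ and $p(r)=\{r,\cdot\}\in(\R^I)^*$. The degree of $n$ is $|n|=\sum n_k$. The Poisson bracket is $\{X^r,X^n\}=\{r,n\}X^{r+n}$. We use the following results of \cite{GHKK}; see Theorems 0.3, 1.13, 3.5, 4.4, Propositions 0.7, 3.6 and Section 7.2 there.

{\bf (T1)} The scattering diagram consists of walls in $(\R^I)^*$. A wall is a cone of codimension one in a hyperplane $n^\perp$, where $n\in\N^I$ is primitive. It carries a function $(1+X^{\ell n})^c$ with positive integers $\ell,c$. There are finitely many walls in each degree $|\ell n|$.

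{\bf (T2)} A {\it broken line} for $r\in\Z^I$ is a piecewise linear path which comes from infinity, ends at a generic point $Q$, and avoids the singular locus of the diagram. Each of its segments carries a term $cX^w$ and has velocity $-p(w)$. The first term is $X^r$. The path may bend where it crosses $n^\perp$, and the new term is then a term of $cX^wF^{|\{w,n\}|}$. Here $F$ is the product of the functions of the walls through that point.

The sum of the final terms is $\vartheta_{r,Q}$. For $Q$ in the positive orthant it is the {\it theta function} $\vartheta_r=X^r(1+\dots)$, with {\it lowest exponent} $r$. For any $Q$ we have $\vartheta_{r,Q}=g_Q(\vartheta_r)$, where $g_Q$ is the exponential of the bracket with a series $\sum_{n\in\N^I\setminus0}a_nX^n$ independent of $r$. We write $f_Q=g_Q(f)$.

{\bf (T3)} The coordinates $X'_k$ of another seed have the form $X^{c_k}(1+\dots)$ as $X\to0$, and the $c_k$ form a basis of $\Z^I$. The cone where all the $c_k$ are positive is the {\it chamber} of this seed. For $Q$ in the chamber, $f_Q$ is the expansion of $f$ in the $X'_k$, with each $X'_k$ replaced by $X^{c_k}$.

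{\bf (T4)} Suppose that the negative orthant is the chamber of a seed. Then the $\vartheta_r$ are Laurent polynomials and form a basis of $\cal O$. This basis has non-negative structure constants and does not depend on the initial seed. The mutation at $k$ changes only the $k$-th coordinate of the lowest exponent:
\begin{equation}\label{trop}
r_k+r_k'=\min\Big(\sum_l\max(\varepsilon_{lk},0)\,r_l,\ \sum_l\max(-\varepsilon_{lk},0)\,r_l\Big).
\end{equation}

\paragraph{2. Two properties of theta expansions.}
Assume the hypothesis of (T4), and let $f=\sum c_r\vartheta_r\in\cal O$. We say that $Q$ is {\it $D$-close} to $r$ if $\langle Q,n\rangle$ has the sign of $\{r,n\}$ for all $n\in\N^I$ with $|n|\leq D$ and $\{r,n\}\neq0$. The first lemma is standard.

\begin{lemma}\label{test}
Let $D\geq|r-r'|$ for all $r'$ with $c_{r'}\ne0$, and let a generic point $Q$ be $D$-close to $r$. Then $c_r$ is the coefficient of $X^r$ in $f_Q$.
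\end{lemma}

{\bf Proof}. Consider a broken line for one of these $r'$ with final exponent $r$. Its last bend would be at a point $Q+t\,p(r)$, $t>0$, of a hyperplane $n^\perp$ with $|n|\leq D$ and $\{r,n\}\neq0$. But $\langle Q,n\rangle+t\{r,n\}\neq0$. So the line is straight and $r'=r$. \eop

The second lemma is a case of valuative independence \cite{CMMM}. We include a proof for completeness.

\begin{lemma}\label{newton}
If $c_r\neq0$, the Newton polytope of $\vartheta_r$ is contained in that of $f$.
\end{lemma}

{\bf Proof}. Let $v$ be a linear form which is injective on $\Z^I$. Such forms are dense. So it is enough to show that for $r\neq r'$ the $v$-maximal exponents of $\vartheta_r$ and $\vartheta_{r'}$ are different, since then the maximal terms cannot cancel.

Suppose that both are equal to $u$. Take broken lines for $r$ and $r'$ with final exponent $u$ and the same endpoint $Q$ in the positive orthant. Traced backwards, they coincide up to a point $x\in n^\perp$. They have a common exponent $w_0$ after $x$, and exponents $w_0-an$ and $w_0-a'n$ before $x$, with $a\neq a'$. Let the later bends be $w_j=w_{j-1}+a_jn_j$ for $1\leq j\leq s$. Put
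$$
L_j(y)=y+\frac{\{y,n_j\}}{\{w_{j-1},n_j\}}\,a_jn_j,\qquad \delta=\prod_j|\{w_{j-1},n_j\}|,\qquad y_0=\delta(a'-a)n .
$$
The maps $L_j$ are invertible, and $L_j(w_{j-1})=w_j$. Put $L=L_s\cdots L_1$.

For a large integer $K$, multiply the exponents of the first line before $x$ by $K$. At $x$ add $((K-\delta)a+\delta a')n$, which gives $Kw_0+y_0$. Then continue with the exponents $L_j\cdots L_1(Kw_0+y_0)$.

All these bends are allowed, because the wall functions have positive coefficients. At $x$, the series $F^e$ contains $X^{an}$ and $X^{a'n}$, where $e=|\{w_0,n\}|$, so $F^{Ke}$ contains the required term. At every other bend, the power of the wall function and the increment of the exponent are multiplied by the same positive number. It is an integer by the choice of $\delta$. The directions tend to the original ones as $K\to\infty$. So we get a broken line with a generic endpoint near $Q$.

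Thus $\vartheta_{Kr}$ contains $X^{Ku+Ly_0}$. By symmetry $\vartheta_{Kr'}$ contains $X^{Ku-Ly_0}$. Since $\vartheta_r^K-\vartheta_{Kr}$ and $\vartheta_{r'}^K-\vartheta_{Kr'}$ have non-negative coefficients, we get $v(\pm Ly_0)\leq0$. Hence $Ly_0=0$, a contradiction. \eop

\paragraph{3. The cylinder.}
Let $N\geq2$ and $I=\{1,\dots,m-1\}\times\Z/2N\Z$. Call $(i,j)$ {\it white} if $i+j$ is even, and {\it black} otherwise. Its horizontal neighbors are $(i,j\pm1)$ and its vertical neighbors are $(i\pm1,j)$. For white $k$ put $\varepsilon_{lk}=-1$ if $l$ is a horizontal neighbor and $\varepsilon_{lk}=1$ if $l$ is a vertical one. Extend by skew-symmetry, the other entries being zero. Consider the element of $PGL_m$
\begin{equation}\label{cyl}
M=\prod_{j=1}^{2N}\Big(\prod_iH_i(X_{i,j})\prod_{i+j\ {\rm even}}F_i\prod_{i+j\ {\rm odd}}E_i\Big).
\end{equation}
For a fixed $j$ the factors $E_i$ and $F_i$ which occur all commute. The matrix $H_i(x)$ commutes with $E_{i'}$ and $F_{i'}$ for $i'\neq i$.

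\begin{theorem}\label{cylinder}
For $\lambda$ in the root lattice, $f=\mm_\lambda(M)$ is a theta function.
\end{theorem}

{\bf Proof}. Write an element of the root lattice as $\mu=\sum\mu_i\alpha_i$, and define $\bar\mu\in\Z^I$ by $\bar\mu_{i,j}=\mu_i$. We take $\lambda$ antidominant.

{\it Step 1. The exponents of $f$.} The function $f$ is an integral combination of characters. Compute them in weight bases. The matrix $H_i(x)$ acts on the weight $\mu$ by $x^{\mu_i}$. Apart from their identity terms, $E_i$ raises $\mu_i$ and $F_i$ lowers it. A white variable $X_{i,j}$ stands between $E_i$ on its left and $F_i$ on its right. So every exponent $r$ of $f$ satisfies
\begin{equation}\label{ineq}
r_k\leq r_l\quad\mbox{if $k$ is white and $l$ is a horizontal neighbor of $k$}.
\end{equation}
The terms for which all these are equalities add up to $\sum_{\mu\in W\lambda}X^{\bar\mu}$.

{\it Step 2. Mutations.} A computation with $2\times2$ matrices gives the identity (cf.\ \cite{FG3})
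$$
E_iH_i(x)F_i=H_i(1+x)\,F_iH_i(x^{-1})E_i\,H_i(1+x)\,H_{i-1}(y)H_{i+1}(y),\qquad y=(1+x^{-1})^{-1}.
$$
Here $H_0$ and $H_m$ are trivial in $PGL_m$. The change of variables is the mutation at a white vertex. Read backwards, it is the mutation at a black one. So after one mutation $M$ is again conjugate to a product of the $E_i$, $F_i$ and $H_i(X'_k)$. Therefore $f\in\cal O$.

Mutating all the black vertices, or all the white ones, changes $\varepsilon$ to $-\varepsilon$ and exchanges all the $E_i$ with the $F_i$. We get the same situation with the colors exchanged, that is, with $j$ shifted by one. Let $s_t$, $t\in\Z$, be the resulting seeds, where $s_{t+1}$ comes from $s_t$ by mutating its black vertices. Up to the shift, $f$ is the same Laurent polynomial in every $s_t$.

{\it Step 3. Chambers.} Suppose that $c_k\in\N^I$. The mutation at $k$ replaces $c_k$ by $-c_k$. It adds $c_k$ to the vectors of the vertical neighbors if $k$ is white, and of the horizontal neighbors if $k$ is black.

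Consider first $s_{-1},s_{-2},\dots$. Identify the basis vectors of a column with the simple roots. The $c$-vectors of the column are then $w(\alpha_i)$, where at each step $w$ is multiplied alternately by the product of the even and of the odd simple reflections. The first $m$ such factors form a reduced expression of the longest element of $W$. So the mutated vectors are positive during $m$ steps, and the chamber of $s_{-m}$ is the negative orthant (cf.\ \cite{K}). Thus (T4) applies.

Now let $t\geq1$, and let $e_k$ be the basis of $\Z^I$. By induction, the $c$-vectors of $s_t$ are
\begin{equation}\label{cvec}
\sum_{|a|\leq t}e_{i,j+a}\ \mbox{ if $(i,j)$ is black in $s_t$},\qquad
-\sum_{|a|\leq t-1}e_{i,j+a}\ \mbox{ if it is white in $s_t$}.
\end{equation}
Both ends of each of these intervals are black in $s_0$. The sum of the vectors (\ref{cvec}) along a row is $\sum_je_{i,j}$.

{\it Step 4. The theta functions which occur.} Let $f=\sum c_r\vartheta_r$, and fix $r$ with $c_r\ne0$. Let $b_t$ be the sum of the black coordinates of the lowest exponent of $\vartheta_r$ in $s_t$. The sum of the white coordinates is $b_{t+1}$. The minimum in (\ref{trop}) is at most the sum over the horizontal neighbors, so
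$$
b_t+b_{t+2}\leq2b_{t+1}.
$$
By Lemma \ref{newton} and Step 2 the sequence $b_t$ is bounded. A bounded concave function on $\Z$ is constant.

Lemma \ref{newton} also shows that $r$ satisfies (\ref{ineq}). Since $b_0=b_1$, all these inequalities are equalities, so $r=\bar\mu$ for some $\mu$. Since $b_0+b_2=2b_1$, the minimum in (\ref{trop}) is attained by the horizontal sum at every black vertex. This means that
$$
\kappa_i:=\mu_{i-1}+\mu_{i+1}-2\mu_i\geq0\qquad(\mu_0=\mu_m=0).
$$
So $\mu$ is antidominant.

{\it Step 5. The coefficients.} The covector $p(\bar\mu)$ equals $\kappa_i$ at the white vertices of the $i$-th row of $s_0$ and $-\kappa_i$ at the black ones. Let $Q_t$ equal $(t+1)\kappa_i$ and $-t\kappa_i$ at these vertices, respectively. Its values on the vectors (\ref{cvec}) are $0$ and $\kappa_i$. So $Q_t$ is in the closure of the chamber of $s_t$.

Since $Q_t/t\to p(\bar\mu)$, for any $D$ and large $t$ this chamber contains generic points $D$-close to $\bar\mu$. The substitution in (T3) takes $X'^{\bar\mu}$ to $X^{\bar\mu}$, by the last sentence of Step 3. By Lemma \ref{test}, $c_{\bar\mu}$ is therefore the coefficient of $X'^{\bar\mu}$ in the expansion of $f$ in $s_t$. By Step 1 it is $1$ for $\mu=\lambda$ and $0$ for any other antidominant $\mu$. Hence $f=\vartheta_{\bar\lambda}$. \eop

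\paragraph{4. Positivity.}
{\bf Proof of Theorem \ref{word}}. Here $\lambda$ is a partition with at most $m$ parts. Adding $(1,\dots,1)$ to $\lambda$ multiplies the polynomial by the monomial $\det M$. So we may assume that $m'=|\lambda|\geq m$. The $m'\times m'$ matrix $M\oplus0$ is a product of the same kind with some variables set to zero, and it gives the same polynomial. So we may assume that $|\lambda|=m$. Then $\lambda-(1,\dots,1)$ is in the root lattice.

Every word in the letters $E_i,F_i$ is a subword of the word in (\ref{cyl}) for large $N$, and a letter is deleted by setting $t=0$. So we may assume that $M$ has this word. We have
$$
1+te_{i,i+1}=H_i(t)E_iH_i(t)^{-1},\qquad 1+te_{i+1,i}=H_i(t)^{-1}F_iH_i(t).
$$
Thus $M$ is conjugate in $PGL_m$ to (\ref{cyl}), where the $X_{i,j}$ are Laurent monomials in our variables. By Theorem \ref{cylinder} the polynomial is $\det M$ times a theta function of the $X_{i,j}$. So its coefficients are non-negative integers. \eop

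{\bf Proof of Theorem \ref{main} a)}. By (B3), in every coordinate system $M_\gamma$ is obtained from a matrix as in Theorem \ref{word} by substituting monomials for the variables. \eop

\section{Simple loops}

In this section $\gamma$ is a simple non-boundary loop and $M=M_\gamma$. Fix a triangulation $T$ without self-folded triangles. Let $\tau$ be the Dehn twist along $\gamma$, in the direction specified below. We let it act on $\X$ so that the coordinates of $\tau^kx$ for $T$ are the coordinates of $x$ for $\tau^k(T)$.

\paragraph{1. The limit of the Dehn twists.}
Put $z={\rm diag}(z_1,\dots,z_m)$.

\begin{lemma}\label{twist}
For every $x\in\X$ we have $d(\tau^kx)\to z(x)$ as $k\to+\infty$.
\end{lemma}

{\bf Proof}. Choose a complete hyperbolic metric of finite area on $S$. Let $p_j$ and $q_j$ be the left and right ends of the edges $e_j$, $0\leq j\leq L$, which cross the axis of $\gamma$. The lifts of $\gamma$ cut the plane into regions. Lift $\tau$ so that it is the identity on the region to the left of the axis, outside the collars of its boundary lines. Choose the direction of the twist so that on the region to the right it agrees in the same sense with the deck transformation $\gamma$.

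A cusp on the left either is fixed by $\tau$, or lies in a $\tau$-invariant arc cut off by another lift of $\gamma$. So the points $\tau^kp_j$ stay away from the ends of the axis. The same holds for the points $\gamma^{-k}\tau^kq_j$. Hence for some $N$ and all $k,j$, the point $\tau^kp_j$ lies behind the edge $\gamma^Ne_0$, and $\tau^kq_j$ lies ahead of $\gamma^{k-N}e_0$.

Let ${\cal B}^+$ be the compact set of flags whose subspaces have non-negative Pl\"ucker coordinates in the basis $b^{e_0}$. Define ${\cal B}^-$ in the same way using $b^{\bar e_0}$. By (B3) the flags ahead of $e_0$ are in ${\cal B}^+$, and those behind $e_0$ are in ${\cal B}^-$. Apply Perron's theorem to the exterior powers of the totally positive matrix $M$. It shows that the sets $M^k{\cal B}^+$ shrink to the attracting flag $F$ of $M$, whose Pl\"ucker coordinates are strictly positive. By (B1) and the Laplace expansion, $F$ is transversal to every flag in ${\cal B}^-$, and hence to every flag in $M^N{\cal B}^-$.

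So the flags at $\tau^kq_j$ tend to $F$. Any subsequence has a further subsequence along which the flags at $\tau^kp_j$ converge to flags transversal to $F$. The bases of the edges $\tau^ke_j$ then converge after rescaling their vectors. We rescale the first and the last basis in the same way, so that $d$ is unchanged. All the limiting transition matrices are lower triangular, since the right flags are all equal to $F$. Their product is a matrix of $M$. So the product of their diagonal parts is $z(x)$. \eop

Let $H$ be the group of positive diagonal matrices of determinant one. The map $d:\R_{>0}^I\to H$ is a homomorphism. Its image is closed, so it contains all the $z(x)$.

In fact $d$ is onto. Otherwise $z^\mu=1$ on $\X$ for some non-zero $\mu$ in the root lattice. Then the non-zero class function $\prod_{w\in W}(z^{w\mu}-1)$ vanishes on $\X$, which is Zariski dense in the moduli space. But $\pi_1(S)$ is free, and a non-trivial word defines a dominant map to $PGL_m$ \cite{B}.

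Write $d^\mu=X^{q(\mu)}$ for real weights $\mu$. We have shown that the linear map $q$ is injective. Denote its image by $K_0$.

For a fundamental weight $\omega$ we have $\mm_\omega(M)=\mm_\omega(d)+R_\omega$, and $R_\omega$ has non-negative coefficients by Theorem \ref{word}. By Lemma \ref{twist}, $R_\omega(\tau^kx)\to0$. So every monomial of $R_\omega$ tends to zero along $\tau^kx$. Let $K$ be the convex cone spanned by $K_0$ and the exponents of all the $R_\omega$. Then $K_0$ is a face of $K$, and
\begin{equation}\label{small}
X^r(\tau^kx)\to0\quad\mbox{for all } r\in K\setminus K_0 .
\end{equation}

Let $g$ be a Laurent polynomial in the $X_k^{1/m}$ with exponents in $K$. Write the sum of its terms with exponents in $K_0$ as $g^0(d)$, where $g^0$ is a linear combination of characters of $H$. The map $g\mapsto g^0$ is a ring homomorphism. A class function $\phi$ is a polynomial in the $\mm_\omega$. So $\phi(M)$ has exponents in $K$, and $\phi(M)^0=\phi$.

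\begin{lemma}\label{sym}
Let $g$ have exponents in $K$ and be invariant under a non-zero power of $\tau$. Then $g=g^0(z)$, and $g^0$ is $W$-invariant.
\end{lemma}

{\bf Proof}. By Lemma \ref{twist} and (\ref{small}), $g(\tau^kx)\to g^0(z(x))$. This proves the first claim.

Given $h\in H$ and $x\in\X$, choose $y\in\R_{>0}^I$ with $d(y)z(x)=h$. Let $y_k$ be the coordinatewise product of $y$ and $\tau^kx$. Then $d(y_k)\to h$, and the monomials in (\ref{small}) still tend to zero. So $g(y_k)\to g^0(h)$, and the characteristic polynomial of $M(y_k)$ tends to that of $h$. Hence $z(y_k)$ tends to the increasing rearrangement $h'$ of $h$. The first claim now gives $g^0(h)=g^0(h')$. \eop

\paragraph{2. Indecomposability.}
{\bf Proof of Theorem \ref{main} b)}. Let $\mm_\lambda(M)=g_1+g_2$ with good positive $g_1,g_2$. Looking at the coordinates for $T$, we see that there are finitely many such decompositions and that the exponents of the $g_i$ are in $K$. The twist $\tau$ permutes the decompositions. So Lemma \ref{sym} applies to $g_1$ and $g_2$.

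The functions $g_i^0$ are $W$-invariant, have non-negative integral coefficients, and add up to the orbit sum $\mm_\lambda$. So one of them is zero, and the corresponding $g_i=g_i^0(z)$ is zero.

If $\phi=\sum c_\lambda\mm_\lambda$, then $c_\lambda$ is the coefficient of $X^{q(\lambda)}$ in $\phi(M)$. Together with a), this proves the second statement. \eop

\paragraph{3. Orbit sums are theta functions.}
{\bf Proof of Theorem \ref{theta}}. Since $S$ has at least two punctures, the hypothesis of (T4) holds, and $\tau$ is a cluster transformation \cite[Theorems 1.2, 1.3]{GS}. Regular functions on the moduli space belong to $\cal O$ \cite{Sh}. In particular $f=\mm_\lambda(M)$ does. We take $\lambda$ antidominant.

Let ${\cal A}\subset\cal O$ be the subalgebra of the functions satisfying the hypotheses of Lemma \ref{sym}. It contains $f$. The theta functions which occur in an element of $\cal A$ are permuted by a power of $\tau$, and have exponents in $K$ by Lemma \ref{newton}. So $\cal A$ is spanned by theta functions.

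{\it Step 1. If $\vartheta_r\in\cal A$, then $r=q(\nu)$ for a real antidominant $\nu$.} Let $\nu$ be an integral antidominant weight. Computing in weight bases with (B3), we see that the exponents of $\mm_\nu(M)$ lie in $q(\nu)+\N^I$. The exponent $q(\nu)$ does occur.

For real antidominant $\nu$, the orbit sum of $z^\nu$ agrees, up to bounded factors, with a product of non-negative powers of the $\mm_\omega(M)$. So on the region where all $X_k\leq1$ it agrees with $X^{q(\nu)}$ up to bounded factors. By Lemma \ref{sym}, $\vartheta_r$ is a positive combination of such orbit sums. On the same region it agrees with $X^r$ up to bounded factors. The claim follows.

{\it Step 2. The form $\{\cdot,\cdot\}$ vanishes on $K_0$.} This form defines a constant Poisson bracket on $H$. The algebra $\cal A$ is closed under the Poisson bracket, and $g\mapsto g^0$ is a Poisson map. By Lemma \ref{sym}, the bracket of any two $W$-invariant functions of the root lattice is $W$-invariant. Their differentials span the cotangent space at a regular point of $H$, so the form is $W$-invariant. The reflection representation of $W$ has no non-zero invariant skew-symmetric form.

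Fix $D$. For series in $X^r{\mathbb Q}[[X]]$, the sign $\equiv$ will mean equality up to terms $X^{r+n}$ with $|n|>D$.

{\it Step 3. If $\vartheta_r\in\cal A$ and $\vartheta_{r,Q}\equiv X^r$ for some $Q$, then $\vartheta_r^0(d)\equiv X^r$.} Choose a linear form $\sigma$ which vanishes on $K_0$ and is positive on $K\setminus K_0$. Modulo degrees above $D$, the automorphisms in (T2) form a unipotent group graded by $\sigma$. So we can factor $g_Q^{-1}=g_+g_0g_-$, where the three Hamiltonians have exponents with $\sigma>0$, $\sigma=0$ and $\sigma<0$ respectively. Then
$$
g_+^{-1}(\vartheta_r)\equiv g_0g_-(X^r).
$$
Comparing the terms with $\sigma=0$ gives $\vartheta_r^0(d)\equiv g_0(X^r)$.

Let $\sum a_nX^n$ be the Hamiltonian of $g_0$. Suppose that $a_n\{r,n\}\neq0$ for some $n$ with $|n|\leq D$, and take $|n|$ minimal. Then $X^{r+n}$ occurs in $g_0(X^r)$. So $n\in K_0$, and $\{r,n\}=0$ by Step 2. This contradiction shows that $g_0(X^r)\equiv X^r$.

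{\it Step 4. The coefficients.} Let $f=\sum c_r\vartheta_r$. All the exponents $r$ which occur lie in $q(\lambda)+\N^I$. Take $D$ at least as large as all their degrees above $q(\lambda)$. Fix one of them, $r_1=q(\nu)$.

Choose an antidominant $\mu$ in the root lattice, in a generic direction near that of $\nu$. We can arrange that for $n\in\N^I$ with $|n|\leq D$:

i) $\{q(\mu),n\}=0$ only if $\{K_0,n\}=0$;

ii) $\{q(\mu),n\}$ has the sign of $\{r_1,n\}$ whenever the latter is non-zero.

\noindent Let a generic point $Q$ be $D$-close to $q(\mu)$. Then it is also $D$-close to $r_1$.

Put $u=Nq(\mu)$. Suppose that $r\in K_0\cap\Z^I$ is within a fixed distance of $u$ and that $N$ is large. We claim that $\vartheta_{r,Q}\equiv X^r$. Indeed, take a broken line whose bends have total degree at most $D$. Its first bend is on a hyperplane $n^\perp$ with $\{r,n\}\neq0$, so $\{q(\mu),n\}\neq0$ by i). For every exponent $w$ on the line, $\{w,n\}$ has the sign of $\{q(\mu),n\}$, which is the sign of $\langle Q,n\rangle$. So the line, traced backwards from $Q$, never meets $n^\perp$. Hence it has no bends.

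We have $\vartheta_u\in\cal A$, since $u$ is the lowest exponent of $\mm_{N\mu}(M)$. Write $f\vartheta_u=\sum a_r\vartheta_r$, and discard the terms of degree more than $D$ above $q(\lambda)+u$. The claim and Step 3 apply to $\vartheta_u$ and to the remaining $\vartheta_r$. Applying first $g_Q$, and then the map $g\mapsto g^0$, to this expansion gives
$$
f_Q\,X^u\equiv\sum a_rX^r\equiv\mm_\lambda(d)\,X^u .
$$
By Lemma \ref{test}, $c_{r_1}$ is the coefficient of $d^\nu$ in $\mm_\lambda(d)$. It is $1$ if $\nu=\lambda$ and $0$ otherwise. So $f=\vartheta_{q(\lambda)}$. \eop

\section{Loops with self-intersections}

We decompose the trace by smoothing a crossing. As in Thurston's work on $m=2$ \cite{Th}, the crossing has to be chosen with care.

\paragraph{1. The choice of a crossing.}
Realize $\pi_1(S)$ as a torsion-free Fuchsian group of finite covolume.

\begin{lemma}\label{cross}
Let $\gamma$ be a hyperbolic element whose axis is crossed by one of its translates. Then $\gamma=ab$, where $a$ and $b$ have lifts $A,B\in SL_2(\R)$ with
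$$
\Tr A\geq2,\qquad\Tr B\geq2,\qquad\Tr A^{-1}B\leq-2 .
$$
\end{lemma}

{\bf Proof}. We may assume that $\gamma=h(\ell)={\rm diag}(e^\ell,e^{-\ell})$ with $\ell>0$. An element $g$ moves the axis to a line crossing it if and only if $0<-g_{12}g_{21}<1$. In this case $-g_{12}g_{21}=\sin^2(\theta/2)$, where $\theta\in(0,\pi)$ is the angle between the oriented lines. Only finitely many angles occur. Choose $a$ for which $\theta$ is the largest.

Multiply $a$ by a power of $\gamma$, and conjugate the group by a diagonal matrix. We can arrange that $A=h(\ell_1)k$ and $B=k^{-1}h(\ell_2)$, where $k$ is the rotation matrix of angle $\pm\theta/2$, $\ell_i\geq0$ and $\ell_1+\ell_2=\ell$. Put $c_i=\cosh\ell_i$ and $s_i=\sinh\ell_i$. Then
$$
\Tr A=2c_1\cos\frac\theta2,\qquad\Tr B=2c_2\cos\frac\theta2,\qquad\Tr A^{-1}B=2(c_1c_2\cos\theta-s_1s_2).
$$
There are no elliptic elements. So $\Tr A,\Tr B\geq2$, and it remains to exclude $\Tr A^{-1}B\geq2$.

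Suppose that this holds and that $\ell_1\leq\ell_2$; otherwise use $B$ in place of $A$. Then $c_1c_2\cos\theta\geq1+s_1s_2>s_1c_2$. So $\cos\theta>s_1/c_1$, and $c_1\sin\theta<1$. For $g=A^2=(\Tr A)A-1$ we get
$$
-g_{12}g_{21}=(\Tr A)^2\sin^2(\theta/2)=c_1^2\sin^2\theta .
$$
This number is strictly between $\sin^2(\theta/2)$ and $1$, contrary to the choice of $\theta$. \eop

By Fricke's theorem \cite[Section 4.3]{Go}, these trace inequalities imply that $a$ and $b$ freely generate the fundamental group of a pair of pants covering $S$. Its coherently oriented boundary loops are $a^{-1}$, $b$ and $b^{-1}a$.

\paragraph{2. An inequality between products of determinants.}
Let $T$ be any ideal triangulation, and let $P$ be a polygon made of triangles of $\widetilde T$. Coorient its sides outwards. List the vectors of their bases in cyclic order along the boundary of $P$.

\begin{lemma}\label{TL}
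Consider $2m$ distinct members of the list whose cyclic order is $U,u,u',U'$ or the reverse, where $U$ and $U'$ consist of $m-1$ vectors each. Then
$$
\det(U,u)\det(U',u')-\det(U,u')\det(U',u)
$$
is a Laurent polynomial with integral coefficients of one sign. This sign depends only on the relative order of the vectors and on the sides to which they belong.
\end{lemma}

{\bf Proof}. Start from one side, cooriented inwards, and glue the Pascal triangles (B2). We get a planar acyclic network with monomial weights, whose path matrix expresses the bases of the other sides. Adjust the common sign of each basis. Then by (B1) the determinants of $m$ vectors, taken in the order of the list, are the minors of the path matrix up to monomial normalizations of the vectors and one overall sign. Denote these determinants, without the sign, by $\Delta_J$.

We use the Temperley--Lieb expansion \cite{Sk}, \cite[Section 3]{L}. For disjoint $J$ and $J'$ it says that $\Delta_J\Delta_{J'}=\sum_\pi F_\pi$, where $\pi$ runs over the non-crossing matchings of $J\cup J'$ which join $J$ to $J'$. The $F_\pi$ have non-negative integral coefficients and depend only on $J\cup J'$ and $\pi$.

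For $J=(U,u)$ and $J'=(U',u')$ there is just one such matching, and it joins $u$ to $u'$. So it also occurs for the second product. Finally, $u$ and $u'$ are neighbors. Hence the signs needed to put the vectors in order are the same for the two products. \eop

\paragraph{3. The decomposition.}

\begin{proposition}\label{dec}
For $\gamma=ab$ as in Lemma \ref{cross}, the function $\Phi=\Tr M_\gamma-\Tr M_a\Tr M_b$ is good positive and non-zero.
\end{proposition}

{\bf Proof}. Consider first the point of $\X$ given by the Fuchsian group and the $m$-dimensional irreducible representation of $SL_2$. An element of trace $t\geq2$ in $SL_2$ has there the trace
$$
\chi(t)=\prod_{k=1}^{m-1}\Big(t-2\cos\frac{k\pi}m\Big),\qquad (t-2)^{m-1}<\chi(t)\leq t^{m-1}.
$$
Lemma \ref{cross} gives $\Tr AB=\Tr A\Tr B-\Tr A^{-1}B\geq\Tr A\Tr B+2$. So $\Phi>0$ at this point. Also $M_\gamma=M_aM_b$ there, and hence on all of $\X$ by continuity.

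It remains to show that for every $T$ the coefficients of $\Phi$ have one sign. We may therefore ignore overall signs, and we denote a loop and its monodromy by the same letter.

Lift $T$ to the pair of pants. The cycles of the dual graph form a subdivided trivalent graph with two vertices. Choose an edge of this graph joining the two vertices. Let $P$ be the polygon formed by the triangles along it, including those at its ends. Contracting the edge gives a planar bouquet of two loops $x,y$. Orient them so that $x$, $y$ and $xy$ are the boundary cycles.

The loop $x$ leaves $P$ through a side $s_x$ and returns through a side $s'_x$, and similarly for $y$. These four sides are distinct, and their cyclic order is $s_x,s_x',s_y,s_y'$ or the reverse. We may exchange $a$ with $b$, exchange $x$ with $y$, reverse both $x$ and $y$, and conjugate. After this there are two cases:
$$
(a,b)=(x^{-1},y)\qquad\mbox{or}\qquad(a,b)=(x,xy).
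$$

By (B3), $\pm x$ is a combination of operators $v\otimes\xi$ whose coefficients are Laurent polynomials with non-negative coefficients. Here $v$ is a basis vector of $s_x$, and $\xi$ belongs to the dual basis of $s_x'$ cooriented inwards. By (B1), $\xi$ is a monomial times $\pm\det(\widehat\xi,\cdot)$, where $\widehat\xi$ consists of $m-1$ basis vectors of the side $s'_x$. The sign does not depend on $\xi$. The same description applies to $y$, and to $x^{-1}$ with the two sides exchanged.

{\it The first case.} Expand $a$ in the operators $v\otimes\xi$ and $b$ in the operators $w\otimes\eta$. A pair of terms contributes to $\Tr ab-\Tr a\Tr b$ the expression
$$
\xi(w)\eta(v)-\xi(v)\eta(w).
$$
The cyclic order is $\widehat\xi,v,w,\widehat\eta$. By Lemma \ref{TL}, all contributions have coefficients of the same sign.

{\it The second case.} Let $\dot y$ act on $\Lambda^2\R^m$ by $u_1\wedge u_2\mapsto yu_1\wedge u_2+u_1\wedge yu_2$. Differentiating $\Tr\Lambda^2(x+t\,xy)$ at $t=0$ gives
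$$
\Tr x\Tr xy-\Tr x^2y=\Tr(\Lambda^2x\circ\dot y).
$$
The $2\times2$ minors of the transition matrices have non-negative coefficients. So $\Lambda^2x$ is a positive combination of operators $(u_1\wedge u_2)\otimes\Omega$, where $u_1,u_2$ are basis vectors of $s_x$ taken in order. As before, $\Omega$ is a monomial times $\pm\det(\widehat\Omega,\cdot,\cdot)$, with a fixed sign and with $m-2$ vectors $\widehat\Omega$ from $s_x'$. Expand $y$ in the operators $w\otimes\xi$. A pair of terms contributes
$$
\xi(u_1)\,\Omega(w\wedge u_2)-\xi(u_2)\,\Omega(w\wedge u_1).
$$
The cyclic order is $\widehat\xi,\{u_1,u_2\},\widehat\Omega,w$. Lemma \ref{TL} applies again, with $U=\widehat\xi$ and $U'=(\widehat\Omega,w)$. \eop

{\bf Proof of Theorem \ref{main} c)}. If $\gamma$ is a non-zero power of a simple non-boundary loop, then $\Tr M_\gamma^n$ is an orbit sum for that loop, and b) applies.

If $\gamma$ is contractible, the trace is $m\geq2$. If $\gamma$ is a power of a boundary loop, the trace is $\sum d_i^n$. Here the $d_i$ are the eigenvalues on the successive quotients of the flag at the puncture. They do not depend on $T$, and they are monomials for every $T$. So in both cases the trace is decomposable.

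In the remaining case, Lemma \ref{cross} applies to $\gamma^n=ab$. Then $\Tr M_\gamma^n=\Tr M_a\Tr M_b+\Phi$ is a decomposition, by a) and Proposition \ref{dec}. \eop

\section{Appendix: monomial characters of the symmetric group}

For a partition $\lambda$ of $m$, the monomial virtual character $\phi^\lambda$ of $W$ is defined by
$$
\mm_\lambda=\sum_\kappa\frac{\phi^\lambda(\kappa)}{|Z_\kappa|}\,p_\kappa .
$$
Here $\kappa$ runs over the cycle types, $Z_\kappa$ is the centralizer, and $p_\kappa$ is the product of power sums. For an interval $J\subset\{1,\dots,m\}$, let $W_J$ be the group of permutations fixing all points outside $J$. The next statement is Conjecture 5.2 of \cite{St}.

\begin{corollary}
For all intervals $J_1,\dots,J_b$ and every partition $\lambda$ of $m$,
$$
\sum_{w_1\in W_{J_1},\dots,w_b\in W_{J_b}}\phi^\lambda(w_1\cdots w_b)\geq0 .
$$
\end{corollary}

{\bf Proof}. For $J=[i,j]$, let $A_J$ be the identity matrix with its $J\times J$ block replaced by a block of ones. Then
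$$
A_J=F_{j-1}\cdots F_i\,D\,E_i\cdots E_{j-1},
$$
where $D$ is diagonal, with zeros in the positions $i+1,\dots,j$ and ones elsewhere. Put $A=A_{J_1}D_1\cdots A_{J_b}D_b$, where $D_k={\rm diag}(t_{k1},\dots,t_{km})$. By Theorem \ref{word}, the coefficient of $\prod t_{ki}$ in $\mm_\lambda(A)$ is non-negative.

The coefficient of the same monomial in $p_\kappa(A)=\prod_j\Tr A^{\kappa_j}$ counts families of closed walks with marked initial points which visit every pair $(k,i)$ exactly once. Such a family determines permutations $w_k\in W_{J_k}$ whose product has type $\kappa$. Each such collection of permutations arises from exactly $|Z_\kappa|$ families. So the coefficient in $\mm_\lambda(A)$ is the sum in the statement. \eop

\end{document}
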